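\documentclass{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Polynomial and Prime Orbits and Pointwise Convergence of the Ergodic
Averages Defined by Arbitrary $L^{p}$-Contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the pointwise ergodic theorems of Bourgain, Wierdl and Nair, which
concern averages along polynomials, along the primes, and along polynomials in
the primes, to every linear contraction of $L^{p}$, where $1<p<\infty$ and
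$p\neq2$. The maximal inequalities hold as well, with constants depending only
on $p$ and the polynomial. The contraction need not be positive or invertible,
and need not act on any other Lebesgue space. For $p=2$ the conclusion fails for
every polynomial. The main step is a multi-frequency maximal estimate, obtained
by factoring the major arc operators through the Ces\`{a}ro averages of a single
contraction on a larger $L^{p}$ space.
\end{abstract}

\section{Introduction}

Let $(\Omega,\mu)$ be a sigma-finite measure space. By a \emph{contraction} of
the complex space $L^{p}(\mu)$ we mean a linear operator of norm at most $1$. We
list the primes as $\ell_{1}<\ell_{2}<\cdots$, and we fix a polynomial
$P\in\mathbb{Z}[x]$ of degree $d\geq1$ with $P(n)\geq0$ for all $n\in\mathbb{N}$.

\begin{definition}
The Ces\`{a}ro, polynomial and prime averages of an operator $T$ are
\[
A_{N}(T)=\frac1N\sum_{n=0}^{N-1}T^{n},\qquad
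B_{N}(T)=\frac1N\sum_{n=1}^{N}T^{P(n)},\qquad
B_{N}^{\prime}(T)=\frac1N\sum_{n=1}^{N}T^{P(\ell_{n})}.
\]
\end{definition}

The starting point is the following theorem, due to Bourgain \cite{Bou} for
$B_{N}$, to Wierdl \cite{Wie} for $B_{N}^{\prime}$ with $P(x)=x$, and to Nair
\cite{Nair} for $B_{N}^{\prime}$ in general.

\begin{theorem}\label{known}
Let $T$ be composition with an invertible measure-preserving transformation of a
probability space, and let $f\in L^{p}$, $1<p<\infty$. Then $\{B_{N}(T)f\}$ and
$\{B_{N}^{\prime}(T)f\}$ converge a.e.
\end{theorem}

For Ces\`{a}ro averages, the passage from transformations to operators on a fixed
$L^{p}$ was made by Ionescu Tulcea \cite{IT} for isometries, by Akcoglu
\cite{Akc} for positive contractions, and by Kan \cite{Kan} for Lamperti
operators. Jones, Olsen and Wierdl \cite{JO,JOW} did the same for subsequence
theorems such as Theorem \ref{known}, reaching all positive contractions. Recent
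work has gone in the noncommutative direction \cite{HLRW,NC}. Some hypothesis is
needed: even the Ces\`{a}ro averages can diverge for contractions of $L^{2}$
\cite{Bur} and for power bounded operators on $L^{p}$ \cite{Ass}. Our main result
shows that, for $p\neq2$, contractivity alone suffices.

\begin{theorem}\label{main}
Let $1<p<\infty$, $p\neq2$, and let $T$ be any contraction of $L^{p}(\mu)$. Then
for every $f\in L^{p}(\mu)$ the sequences $\{B_{N}(T)f\}$ and
$\{B_{N}^{\prime}(T)f\}$ converge $\mu$-a.e.\ and in norm, and
\[
\Big\|\sup_{N}|B_{N}(T)f|\Big\|_{p}+\Big\|\sup_{N}|B_{N}^{\prime}(T)f|\Big\|_{p}
\leq C_{p,P}\|f\|_{p}.
\]
\end{theorem}

The proof is given in \S\ref{s5}. Neither the scalar field nor sigma-finiteness
matters.

\begin{corollary}
Theorem \ref{main} holds for the real or complex $L^{p}$ space of an arbitrary
measure space.
\end{corollary}

\begin{proof}
The complexification of a contraction of real $L^{p}$ is a contraction, as one
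sees by applying the operator to $\re(e^{it}f)$ and integrating $p$-th powers in
$t$. The functions $T^{n}f$, $n\geq0$, all vanish off one sigma-finite set $Y$.
Apply Theorem \ref{main} to the contraction $\chi_{Y}T$ of $L^{p}(Y)$, under which
$f$ has the same orbit.
\end{proof}

\begin{remark}
The extensions in \cite{JO,JOW} transfer estimates from $\mathbb{Z}$ by means of
positivity, a Lamperti structure, or a dilation. A general contraction offers none
of these; indeed, convolution inequalities need not transfer with the same
constant \cite{Dru}. We have not found even the case of Ces\`{a}ro averages in the
literature (compare the introduction of \cite{CD}), so we prove it in
\S\ref{s3}. It is only an input, however. The circle method involves the operators
$e^{2\pi ia/b}T$ with $b\approx R$. There are about $R^{2}$ of them, while the
Gauss sums gain only a small power of $R$. The usual remedy is Plancherel's
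theorem followed by interpolation, and this cannot be applied to an operator that
acts on $L^{p}$ alone. Overcoming this is the purpose of the paper.
\end{remark}

Our approach is modeled on that of Berkson and Demeter \cite{BD}, who carried the
double recurrence theorems over to $L^{p}$-isometries. They use Lamperti's theorem
\cite{Lam} to commute an isometry with the nonlinear expressions in an oscillation
estimate, and then read an inequality for sequences along a finite window of an
orbit. Each of these two steps has a substitute for contractions: an approximate
Lamperti property (Lemma \ref{lamperti}), and a window argument valid one scale at
a time (Lemma \ref{window}).

Background material is gathered in \S\ref{s2}. In \S\ref{s3} we prove oscillation
estimates for Ces\`{a}ro averages, in a form that survives composition with an
arbitrary bounded operator. In \S\ref{s4} we use them to treat all the rational
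frequencies of a given height at once. Theorem \ref{main} follows in \S\ref{s5},
and \S\ref{s6} contains the counterexample for $p=2$ and an illustration.

We write $e(t)=e^{2\pi it}$, $q^{\prime}=q/(q-1)$, and
$\widehat{K}(\xi)=\sum_{n}K(n)e(n\xi)$. The constants implied by $\lesssim$ and
$\approx$ may depend on the exponents, on $P$, and on parameters that have been
fixed. They never depend on an operator, a measure space, or the dimension of an
auxiliary Hilbert space.

\section{Background Material}\label{s2}

Let $1<q<\infty$, and let $H$ be a finite-dimensional complex Hilbert space. For
$x\in H$ and $a,t\geq0$ put
\[
Jx=J_{q}x=|x|^{q-2}x,\qquad\Phi_{q}(a,t)=t^{2}(a+t)^{q-2},
\]
with $J0=0$ and $\Phi_{q}(0,0)=0$. Note that $J_{q^{\prime}}J_{q}x=x$. The
following facts are standard (see \cite{DE}).

\begin{lemma}\label{elem}
\begin{enumerate}
\item[(a)] $\Phi_{q}(a,\cdot)$ is increasing and convex, and
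$\Phi_{q}(a,st)\leq\max\{s^{2},s^{q}\}\Phi_{q}(a,t)$ for $s\geq0$. If $q<2$, then
$\Phi_{q}(a,t)$ is non-increasing in $a$ and at most $t^{q}$. If $q>2$, it is at
least $t^{q}$.
\item[(b)] For $\epsilon>0$,
$st\leq\epsilon\Phi_{q}(a,t)+C_{\epsilon}\Phi_{q^{\prime}}(a^{q-1},s)$, and the
same holds with $\epsilon$ and $C_{\epsilon}$ interchanged.
\item[(c)] $|y|^{q}-|x|^{q}-q\re(y-x,Jx)\approx\Phi_{q}(|x|,|x-y|)
\approx\Phi_{q^{\prime}}(|Jx|,|Jx-Jy|)$.
\item[(d)] $\Phi_{q}(|x|,t)\lesssim\Phi_{q}(|y|,t)+\Phi_{q}(|y|,|x-y|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) With $\tau=t/(a+t)$, the second derivative in $t$ is $(a+t)^{q-2}$ times
$2+4(q-2)\tau+(q-2)(q-3)\tau^{2}$. This is monotone on $[0,1]$, with end values
$2$ and $q(q-1)$. The rest is immediate.

(b) The quantity $s_{0}=t(a+t)^{q-2}$ increases with $t$, and
$s_{0}(a^{q-1}+s_{0})^{q^{\prime}-2}\approx t$. The cases $s\leq s_{0}$ and
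$s>s_{0}$ give $st\lesssim\Phi_{q}(a,t)+\Phi_{q^{\prime}}(a^{q-1},s)$. Now rescale
and use (a).

(c) The Hessian of $|x|^{q}$ is comparable to $|x|^{q-2}I$, so Taylor's formula
gives the first equivalence. The left side equals $q-1$ times the corresponding
expression for $q^{\prime}$ and the pair $(Jy,Jx)$. The second equivalence follows,
because $|x|+|x-y|\approx|y|+|x-y|$ for any two vectors.

(d) If $t\geq|x-y|$, then $|x|+t\approx|y|+t$. Otherwise increase $t$ to $|x-y|$.
\end{proof}

For $u,v\in L^{q}(\mu;H)$, $g\in L^{q^{\prime}}(\mu;H)$ and $0\leq a\in L^{q}(\mu)$
we write
\[
\langle u,g\rangle=\re\int(u,g)\,d\mu,\qquad
[v]_{a}=\int\Phi_{q}(a,|v|)\,d\mu,\qquad
\varrho(u,v)=[u-v]_{|u|}.
\]
The exponent in $J$ and in $[\,\cdot\,]_{a}$ is always that of the space containing
the argument. The functional $[\,\cdot\,]_{a}$ is convex, satisfies
$[u+v]_{a}\lesssim[u]_{a}+[v]_{a}$, and changes by a bounded factor when $a$ is
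replaced by a comparable function. By Lemma \ref{elem},
$\varrho(u,v)\approx\varrho(v,u)$ and
$\varrho(u,w)\lesssim\varrho(u,v)+\varrho(v,w)$. Repeated bisection then gives
\begin{equation}\label{chain}
\varrho(u_{0},u_{n})\lesssim n^{C}\sum_{j<n}\varrho(u_{j},u_{j+1}).
\end{equation}
By the Marcinkiewicz--Zygmund theorem, a bounded operator between $L^{q}$ spaces
acts on Hilbert space valued functions with the same norm. We use the same letter
for this extension.

We need two results from the circle method. The first is the Ionescu--Wainger
theorem \cite[Theorem 1.5]{IW}, \cite[Theorem 2.1]{MSZ}, with its logarithmic bound
weakened to a small power. Fix an even real $\zeta\in C^{\infty}(\mathbb{R})$
supported in $[-1/2,1/2]$, with $\zeta(0)=1$.

\begin{theorem}\label{IWthm}
Let $0<\delta<1$. For all sufficiently large integers $R$ there are sets
$\Gamma_{R}\subseteq\mathbb{Q}/\mathbb{Z}$, increasing with $R$, with the following
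properties. The set $\Gamma_{R}$ consists of all reduced fractions whose
denominators lie in a certain subset of $[1,\exp(R^{\delta})]$ containing
$1,\dots,R$. For $1<q<\infty$ and $0<\varepsilon\leq\exp(-R^{2\delta})$, the
multiplier $\sum_{\lambda\in\Gamma_{R}}\zeta((\xi-\lambda)/\varepsilon)$ has norm
at most $C_{q,\delta}R^{\delta}$ on $\ell^{q}(\mathbb{Z})$.
\end{theorem}

For the second result, let $\varpi$ be either the constant $1$ or the function
equal to $\log n$ at primes $n$ and to $0$ elsewhere. For real $N>0$ let
\[
K_{N}=\frac1N\sum_{N/2<n\leq N}\varpi(n)\,\chi_{\{P(n)\}}.
\]
For a reduced fraction $a/b$, let $G(a/b)$ be the mean of $e(aP(m)/b)$ over all
residues $m$ modulo $b$ in the first case, and over the reduced residues in the
second. The next proposition collects the classical estimates of Weyl, Vinogradov
and Hua, and the usual consequence of the Siegel--Walfisz theorem; see
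\cite{Hua} and \cite{Bou,MST,Nair,Tro}.

\begin{proposition}\label{sums}
There is $\gamma>0$ such that $|G(a/b)|\lesssim b^{-\gamma}$. For each $A>0$, all
sufficiently large $B$ have the following property for $N\geq3$. If
$\xi=a/b+\beta$ with $(a,b)=1$, $b\leq(\log N)^{B}$ and
$|\beta|\leq N^{-d}(\log N)^{B}$, then
\[
\widehat{K_{N}}(\xi)=G(a/b)\,\frac1N\int_{N/2}^{N}e(\beta P(t))\,dt
+O((\log N)^{-A}).
\]
If $\xi$ has no such representation, then
$\widehat{K_{N}}(\xi)=O((\log N)^{-A})$.
\end{proposition}

\section{Oscillation Estimates for the Ces\`{a}ro Averages of a
Contraction}\label{s3}

Let $S$ be a contraction of $L^{q}(\mu)$. We measure the failure of invariance
under $S$ by
\begin{gather*}
E_{S}(u)=\langle u-Su,Ju\rangle,\qquad
\E(u)=\sup_{n\geq1}n^{-1/2}E_{S^{n}}(u),\\
\Theta(v;a)=\sup_{m\geq0}2^{-m/2}\,[v-S^{2^{m}}v]_{a}.
\end{gather*}
The same quantities for $S^{\ast}$ on $L^{q^{\prime}}(\mu)$ are denoted by
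$\E^{\ast}$ and $\Theta^{\ast}$. The advantage of $\E$ is that it is self-dual,
and the advantage of $\Theta$ is that it is convex in $v$.

\begin{lemma}\label{energy}
For $u,v\in L^{q}(\mu;H)$ the following hold.
\begin{enumerate}
\item[(a)] $E_{S}(u)=E_{S^{\ast}}(Ju)$, and
$[u-Su]_{|u|}+[Ju-S^{\ast}Ju]_{|Ju|}\lesssim E_{S}(u)$.
\item[(b)] $|\langle v-Sv,Ju\rangle|\leq\epsilon E_{S}(u)+C_{\epsilon}[v]_{|u|}$,
and the same holds with $\epsilon$ and $C_{\epsilon}$ interchanged.
\item[(c)] $E_{S}(u)\lesssim E_{S}(v)+\varrho(u,v)$.
\item[(d)] $\Theta(u;|u|)\approx\E(u)=\E^{\ast}(Ju)\approx\Theta^{\ast}(Ju;|Ju|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both energies in (a) equal $\|u\|_{q}^{q}-\langle Su,Ju\rangle$. By Lemma
\ref{elem}(c),
\[
[u-Su]_{|u|}\lesssim\|Su\|_{q}^{q}-\|u\|_{q}^{q}+qE_{S}(u)\leq qE_{S}(u),
\]
and likewise for $S^{\ast}$. For (b), move $I-S$ across the pairing and use (a) and
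Lemma \ref{elem}(b). For (c), write
\[
E_{S}(u)=\langle(I-S)(u-v),Ju\rangle+\langle v-Sv,Ju-Jv\rangle+E_{S}(v).
\]
The first term is at most $\frac12E_{S}(u)+C\varrho(u,v)$ by (b). The second is
$\lesssim E_{S}(v)+\varrho(u,v)$ by (a) and Lemma \ref{elem}(b),(c).

In view of (a), part (d) reduces to $\E(u)\lesssim\Theta(u;|u|)$. Put
$E_{n}=E_{S^{n}}(u)\in[0,2\|u\|_{q}^{q}]$, and use the identity
\begin{equation}\label{cocycle}
E_{n}+E_{n^{\prime}}-E_{n+n^{\prime}}
=\langle(I-S^{n^{\prime}})(I-S^{n})u,Ju\rangle.
\end{equation}
With $n^{\prime}=n$, (b) gives $\frac32E_{n}\leq E_{2n}+C[u-S^{n}u]_{|u|}$. Since
$\sqrt2<\frac32$, it follows that
$\E_{0}:=\sup_{m}2^{-m/2}E_{2^{m}}\lesssim\Theta(u;|u|)$. Any $n$ which is not a
power of $2$ equals $2^{m}+n^{\prime}$ with $1\leq n^{\prime}<n/2$. Then
(\ref{cocycle}), (a) and (b) give $E_{n}\leq\frac54E_{n^{\prime}}+CE_{2^{m}}$.
Hence $\E(u)\leq\frac{5}{4\sqrt2}\E(u)+C\E_{0}$, and $\frac{5}{4\sqrt2}<1$.
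\end{proof}

An isometry of Lamperti type commutes with multiplication of a vector by a function
of the ratios of its coordinates. The next lemma is our substitute for this fact,
and it is where the exponent $2$ must be excluded. Passing back and forth through
the duality map is an idea from Ando's work on contractive projections \cite{And}.

\begin{lemma}\label{lamperti}
Let $1<r<2$, let $S$ be a contraction of $L^{r}(\mu)$, and let
$\chi\in C^{\infty}[0,1]$. For $U=(x,W)\in L^{r}(\mu;\mathbb{C}\oplus H)$ put
$s=|x|^{2}/|U|^{2}$, with $s=0$ where $U=0$. Then
$\Theta(\chi(s)U;|U|)\leq C_{r,\chi}\,\E(U)$.
\end{lemma}

\begin{proof}
Fix any Hilbert space valued $V\in L^{r}$. For bounded measurable scalar functions
$m$ put
\[
\mathcal{N}(m)=\Theta(mV;|V|),\qquad
\mathcal{N}^{\ast}(m)=\Theta^{\ast}(mJV;|JV|).
\]
Since $J(mV)=(Jm)JV$, Lemma \ref{energy}(d) shows that
\begin{equation}\label{swap}
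\mathcal{N}(m)\approx\mathcal{N}^{\ast}(Jm)\quad\text{whenever }|m|\approx1.
\end{equation}
In particular $\mathcal{N}(m)\approx\mathcal{N}^{\ast}(m)$ if $|m|=1$. We have
$J(1+z)=1+\frac r2z+(\frac r2-1)\bar{z}+O(|z|^{2})$ and $r\neq2$. So we can fix
$\epsilon\in(0,\frac12)$ with $c_{0}=\int_{0}^{1}J(1+\epsilon e(t))e(t)\,dt\neq0$.
If $|m_{1}|=|m_{2}|=1$, a translation in $t$ gives
\[
\int_{0}^{1}J(m_{1}+\epsilon e(t)m_{2})\,e(t)\,dt=c_{0}\,m_{1}^{2}\overline{m_{2}}.
\]
By convexity and (\ref{swap}),
\[
\mathcal{N}(m_{1}^{2}\overline{m_{2}})
\lesssim\sup_{t}\mathcal{N}(m_{1}+\epsilon e(t)m_{2})
\lesssim\mathcal{N}(m_{1})+\mathcal{N}(m_{2}).
\]
Now let $|m|=1$. The choice $m_{1}=1$, $m_{2}=m$ bounds $\mathcal{N}(\overline{m})$.
Every integer of modulus at most $2^{l+1}$ has the form $2j$ or $2j-1$ with
$|j|\leq2^{l}$. Induction on $l$ therefore gives
$\mathcal{N}(m^{j})\lesssim(1+|j|)^{C}(\mathcal{N}(1)+\mathcal{N}(m))$ for all
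$j\in\mathbb{Z}$. If $\Psi$ is smooth on the unit circle, regard its Fourier series
as a convex combination with weights proportional to $(1+|j|)^{-2}$. The rapid decay
of the coefficients yields
\begin{equation}\label{smooth}
\mathcal{N}(\Psi(m))\leq C_{r,\Psi}(\mathcal{N}(1)+\mathcal{N}(m)).
\end{equation}

It remains to produce a suitable $m$. The map $\Lambda(x,W)=(2x,W)$ commutes with
$S$ and $S^{\ast}$. Hence $\E^{\ast}(J\Lambda U)=\E(\Lambda U)\lesssim\E(U)$, and
the function
\[
\Lambda^{-1}J\Lambda U=(1+3s)^{(r-2)/2}JU
\]
has $\Theta^{\ast}(\,\cdot\,;|JU|)\lesssim\E(U)$. By (\ref{swap}) with $V=U$, the
real function $\xi=(1+3s)^{(r-2)/(2r-2)}$ satisfies
$\Theta(\xi U;|U|)\lesssim\E(U)$. Now take
\[
V=(1-i\xi)U,\qquad m=\frac{1+i\xi}{1-i\xi}.
\]
Then $|V|\approx|U|$, $|m|=1$, and $\mathcal{N}(1)+\mathcal{N}(m)\lesssim\E(U)$.
The map $s\mapsto m$ is a smooth embedding of $[0,1]$ in the circle. So there is a
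smooth $\Psi$, depending only on $r$ and $\chi$, with $\Psi(m)=\chi(s)/(1-i\xi)$.
Since $\Psi(m)V=\chi(s)U$, (\ref{smooth}) finishes the proof.
\end{proof}

This lemma lets us transfer an inequality for scalar sequences. The inequality is in
the spirit of the pathwise proofs of Doob's theorem \cite{ABPST}.

\begin{proposition}\label{path}
For $1<r<2$ there is $\nu=\nu(r)\in\mathbb{N}$ with the following property. Let $S$
be a contraction of $L^{r}(\mu)$, let $x_{0},\dots,x_{K}\in L^{r}(\mu)$, and put
$x_{K+1}=0$. Then there are Hilbert space valued $U_{j}\in L^{r}$ with first
coordinate $x_{j}$ such that, if $Y_{j}=|U_{j}|^{r-2}x_{j}$ denotes the first
coordinate of $JU_{j}$,
\begin{gather}
\Big\|\max_{j}|x_{j}|\Big\|_{r}^{r}
\lesssim\sum_{j=0}^{K}\langle x_{j}-x_{j+1},Y_{j}\rangle,\label{path1}\\
\sum_{j=0}^{K}2^{\nu j/2}\E(U_{j})\lesssim\sum_{j=0}^{K}2^{\nu j/2}\E(x_{j}).
\label{path2}
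\end{gather}
\end{proposition}

\begin{proof}
Fix a smooth $\chi:[0,1]\to[0,1]$ equal to $0$ on $[0,\frac12]$ and to $1$ on
$[\frac34,1]$. Starting from $W_{K+1}=0$, define downwards
\[
U_{j}=(x_{j},W_{j+1}),\qquad s_{j}=|x_{j}|^{2}/|U_{j}|^{2},\qquad
W_{j}=(\chi(s_{j})x_{j},W_{j+1}).
\]
Then $\frac12|U_{j}|\leq|W_{j}|\leq|U_{j}|$, so Lemma \ref{lamperti} gives
$\E(W_{j})\lesssim\E(U_{j})$. Since $r<2$, $\Theta(v;a)$ is non-increasing in $a$,
and so $\E(U_{j})\lesssim\E(x_{j})+\E(W_{j+1})$. Thus
$\E(U_{j})\leq C_{1}(\E(x_{j})+\E(U_{j+1}))$, with $U_{K+1}=0$. This gives
(\ref{path2}) as soon as $2^{\nu/2}\geq2C_{1}$.

For (\ref{path1}) we work at a fixed point of $\Omega$. Put $w_{j}=|W_{j}|$ and
$F(x,w)=(|x|^{2}+w^{2})^{r/2}-w^{r}\geq0$. By convexity in $x$,
\[
F(x_{j},w_{j+1})-F(x_{j+1},w_{j+1})
\leq r\re\big((x_{j}-x_{j+1})\overline{Y_{j}}\big).
\]
If $w_{j}>w_{j+1}$, then $s_{j}>\frac12$, and so $w_{j}^{2}\leq2|x_{j}|^{2}$. For
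$0<w\leq w_{j}$ we then have $-\partial_{w}F(x_{j},w)\geq crw^{r-1}$, where
$c=1-(3/2)^{r/2-1}>0$. In every case, therefore,
\[
F(x_{j},w_{j})-F(x_{j},w_{j+1})+c(w_{j}^{r}-w_{j+1}^{r})\leq0.
\]
Add the two displays and sum over $j$. The left side telescopes to
$F(x_{0},w_{0})+cw_{0}^{r}$. Since $|x_{j}|\leq2w_{j}\leq2w_{0}$, integration gives
(\ref{path1}).
\end{proof}

For the rest of this section $T$ is a contraction of $L^{p}(\mu)$,
$A_{N}=A_{N}(T)$, $f\in L^{p}(\mu)$, $z_{k}=A_{2^{k}}f$, and
$\kappa=(\min\{p,2\}-1)/4$. The next lemma is related to the norm variation
estimates of \cite{AR}.

\begin{lemma}\label{osc}
There are $\beta_{k}\geq0$ with $\sum_{k}\beta_{k}\lesssim\|f\|_{p}^{p}$ such that:
\begin{enumerate}
\item[(a)] $\E(z_{k})\lesssim2^{-k/2}\beta_{k}$, where $\E$ is formed with $T$;
\item[(b)] if $0\leq l\leq k$ and $h=2^{k-l}$, then
$\sum_{N}[A_{N+h}f-A_{N}f]_{|z_{k}|}\lesssim2^{-2\kappa l}\beta_{k}$, where $N$ runs
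over the multiples of $h$ in $[2^{k},2^{k+1})$;
\item[(c)] if $k<k^{\prime}$, then $\varrho(z_{k^{\prime}},z_{k})\lesssim
\|z_{k}\|_{p}^{p}-\|z_{k^{\prime}}\|_{p}^{p}+\beta_{k^{\prime}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $E_{n}$ for $E_{T^{n}}$, and put
$\alpha_{k}=\|z_{k}\|_{p}^{p}-\|z_{k+1}\|_{p}^{p}$. The function $z_{k+1}$ is the
midpoint of $z_{k}$ and $T^{2^{k}}z_{k}$. Apply Lemma \ref{elem}(c) with $x=z_{k+1}$
and with each of these two functions as $y$, and add. This gives
$\varrho(z_{k+1},z_{k})\lesssim\alpha_{k}$. With $x=z_{k}$ and $y=z_{k+1}$, the same
lemma gives $E_{2^{k}}(z_{k})\lesssim\alpha_{k}$. Define
$\beta_{k}=\sum_{j\geq0}2^{-\kappa|j-k|}\alpha_{j}$. By (\ref{chain}),
\[
\alpha_{m}+\varrho(z_{m},z_{k})\lesssim2^{2\kappa|m-k|}\beta_{k}.
\]
Lemma \ref{energy}(a),(c) and Lemma \ref{elem}(d) now give, for all $m,k,n\geq0$,
\begin{gather}
E_{2^{m}}(z_{k})\lesssim2^{2\kappa|m-k|}\beta_{k},\label{o1}\\
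[z_{m}-T^{n}z_{m}]_{|z_{k}|}\lesssim E_{n}(z_{k})+2^{2\kappa|m-k|}\beta_{k}.
\label{o2}
\end{gather}

(a) We bound $\Theta(z_{k};|z_{k}|)$, noting that $2\kappa\leq\frac12$. The terms
with $m\geq k$ are covered by (\ref{o1}). For $m<k$ we have
$(I-T^{2^{m}})z_{k}=2^{m-k}(I-T^{2^{k}})z_{m}$. So (\ref{o1}) and (\ref{o2}) give
$[z_{k}-T^{2^{m}}z_{k}]_{|z_{k}|}\lesssim2^{(m-k)(1-2\kappa)}\beta_{k}$, which
suffices.

(b) With $m=k-l$,
\[
A_{N+h}f-A_{N}f=\frac{h}{N+h}\,(T^{N}z_{m}-A_{N}f),
\]
and $A_{N}f$ is an average of functions $T^{n}z_{m}$ with $n<N$. By convexity,
(\ref{o2}) and (a), each of the $2^{l}$ terms is
$\lesssim2^{-l\min\{p,2\}}2^{2\kappa l}\beta_{k}$.

(c) Let $v=z_{k}$ and $u=z_{k^{\prime}}$. Then $u=Sv$, where $S$ is an average of
powers $T^{n}$ with $n<2^{k^{\prime}}$. By (a), $E_{S}(u)\lesssim\beta_{k^{\prime}}$.
By Lemma \ref{energy}(b),
\[
\langle v-u,Ju\rangle=\langle(I-S)(v-u),Ju\rangle+E_{S}(u)
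\geq-\epsilon\varrho(u,v)-C_{\epsilon}\beta_{k^{\prime}}.
\]
Insert this in
$\varrho(u,v)\lesssim\|v\|_{p}^{p}-\|u\|_{p}^{p}-p\langle v-u,Ju\rangle$, and take
$\epsilon$ small.
\end{proof}

We can now prove the two facts about Ces\`{a}ro averages that will be used later.
The second is needed because a bounded operator does not, in general, preserve
maximal estimates.

\begin{theorem}\label{cesaro}
Let $1<p<\infty$, $p\neq2$.
\begin{enumerate}
\item[(i)] $\|\sup_{N}|A_{N}f|\|_{p}\leq C_{p}\|f\|_{p}$, and $\{A_{N}f\}$ converges
a.e.
\item[(ii)] If $\mathcal{S}$ is a bounded operator from $L^{p}(\mu)$ to another
$L^{p}$ space, and $X\geq16$, then
\[
\Big\|\max_{N\leq X}|\mathcal{S}A_{N}f|\Big\|_{p}
\leq C_{p}\,(\log\log X)\,\|\mathcal{S}\|\,\|f\|_{p}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We first show that $z^{\ast}=\sup_{k}|z_{k}|$ satisfies
$\|z^{\ast}\|_{p}\lesssim\|f\|_{p}$. Let $r=\min\{p,p^{\prime}\}$ and $\nu=\nu(r)$.
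It is enough to bound $\max_{0\leq j\leq K}|A_{t_{j}}f|$, where
$t_{j}=2^{k_{0}+\nu j}$ and $0\leq k_{0}<\nu$, uniformly in $K$.

Suppose that $p<2$. Apply Proposition \ref{path} with $S=T$ and
$x_{j}=A_{t_{j}}f$. The term $j=K$ of (\ref{path1}) is at most $\|f\|_{p}^{p}$. For
$j<K$, the term is an average of numbers
$\Xi(n)=\langle(I-T^{n})x_{j},Y_{j}\rangle$ with $n<t_{j+1}$. By Lemma
\ref{elem}(b), with $a=|U_{j}|$, and Lemma \ref{energy}(a),
\[
|2\Xi(n)-\Xi(2n)|=|\langle(I-T^{n})x_{j},(I-T^{\ast n})Y_{j}\rangle|
\lesssim n^{1/2}\E(U_{j}).
\]
Since $\Xi$ is bounded, iteration gives $|\Xi(n)|\lesssim n^{1/2}\E(U_{j})$. By
(\ref{path2}) and Lemma \ref{osc}(a), the right side of (\ref{path1}) is
$\lesssim\|f\|_{p}^{p}$.

Suppose that $p>2$, and let $S=T^{\ast}$. Let $g_{0},\dots,g_{K}\in L^{r}(\mu)$ have
disjoint supports and $\sum\|g_{j}\|_{r}^{r}=1$. Put
$x_{j}=\sum_{i\geq j}A_{t_{i}}(S)g_{i}$ and $M=\max_{j}|x_{j}|$. By duality it
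suffices to show that $\|M\|_{r}\lesssim1$. We have
\[
\|(I-S^{n})x_{j}\|_{r}\leq2\sum_{i\geq j}\min\{1,n/t_{i}\}\|g_{i}\|_{r}
\leq2\sum_{i\geq j}(n/t_{i})^{1/(2r)}\|g_{i}\|_{r}.
\]
Since $[v]_{a}\leq\|v\|_{r}^{r}$, Lemma \ref{energy}(d) gives
$\sum_{j}t_{j}^{1/2}\E(x_{j})\lesssim1$. Take $U_{j},Y_{j}$ from Proposition
\ref{path}. Then $|Y_{j}|\leq M^{r-1}$. Since $p>2$, Lemma \ref{energy}(a) gives
$\|A_{t_{j}}Y_{j}-Y_{j}\|_{p}^{p}\lesssim t_{j}^{1/2}\E(U_{j})$. By (\ref{path1}),
H\"{o}lder's inequality and (\ref{path2}),
\[
\|M\|_{r}^{r}\lesssim\sum_{j}\langle g_{j},A_{t_{j}}Y_{j}\rangle
\lesssim\|M\|_{r}^{r-1}+1.
\]
So $\|M\|_{r}\lesssim1$, and the bound for $z^{\ast}$ holds in both cases.

Next put $\sigma=\max\{p,2\}$. Suppose that functions $\Delta_{i}$ satisfy
$\sum_{i}[\Delta_{i}]_{a_{i}}\lesssim\eta\|f\|_{p}^{p}$, where $a_{i}\leq z^{\ast}$
and $0<\eta\leq1$. We claim that
\begin{equation}\label{sq}
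\Big\|\Big(\sum_{i}|\mathcal{S}\Delta_{i}|^{\sigma}\Big)^{1/\sigma}\Big\|_{p}
\lesssim\eta^{1/\sigma}\|\mathcal{S}\|\,\|f\|_{p}.
\end{equation}
We may assume that the family is finite. Since $\mathcal{S}$ extends to both
$L^{p}(\ell^{p})$ and $L^{p}(\ell^{2})$, we may also assume $\mathcal{S}=I$. For
$p>2$ the claim follows from $t^{p}\leq\Phi_{p}(a,t)$. For $p<2$, the function
$\Sigma=(\sum|\Delta_{i}|^{2})^{1/2}$ has
$[\Sigma]_{z^{\ast}}\leq\sum_{i}[\Delta_{i}]_{a_{i}}$. The cases
$\Sigma\leq\eta^{1/2}z^{\ast}$ and $\Sigma>\eta^{1/2}z^{\ast}$ show that
\[
\Sigma^{p}\lesssim\eta^{p/2}(z^{\ast})^{p}+\eta^{p/2-1}\Phi_{p}(z^{\ast},\Sigma),
\]
and integration proves (\ref{sq}).

If $2^{k}\leq N<2^{k+1}$, binary expansion writes $A_{N}f-z_{k}$ as a sum containing,
for each $l$, at most one of the differences in Lemma \ref{osc}(b). For fixed $l$,
apply (\ref{sq}) with $\eta=2^{-2\kappa l}$ to all of these differences, for all
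$k\geq l$. Summing over $l$ gives
\begin{equation}\label{short}
\Big\|\sup_{k}\max_{2^{k}\leq N<2^{k+1}}|\mathcal{S}(A_{N}f-z_{k})|\Big\|_{p}
\lesssim\|\mathcal{S}\|\,\|f\|_{p}.
\end{equation}
With $\mathcal{S}=I$ this proves the inequality in (i). Convergence follows by the
Banach principle. Indeed $\ker(I-T)+(I-T)L^{p}$ is dense by the mean ergodic
theorem, and $\sum_{N}\|A_{N}(I-T)g\|_{p}^{p}<\infty$ for every $g$.

For (ii) we use the Rademacher--Menshov argument. If $k<2^{n}$, then $z_{k}-z_{0}$
is a sum containing, for each $l<n$, at most one difference
$z_{(i+1)2^{l}}-z_{i2^{l}}$. For fixed $l$ these differences satisfy the hypothesis
of (\ref{sq}) with $\eta=1$, by Lemma \ref{osc}(c). Hence
$\|\max_{k<2^{n}}|\mathcal{S}z_{k}|\|_{p}\lesssim(n+1)\|\mathcal{S}\|\|f\|_{p}$.
Together with (\ref{short}) this proves (ii).
\end{proof}

\section{Lifted and Transferred Multi-Frequency Estimates}\label{s4}

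Let $Z$ be a finite probability space, and let $K$ be a summable function from
$\mathbb{Z}$ to $L^{q}(Z)$. We denote by $\|K\|_{[q]}$ the norm of the operator
\[
a\mapsto\sum_{n}K(n)(y)\,a(x+n),\qquad(y,x)\in Z\times\mathbb{Z},
\]
from $\ell^{q}(\mathbb{Z})$ to $L^{q}(Z\times\mathbb{Z})$. If $K$ has finite support
in $[0,\infty)$, we put $K(T)f=\sum_{n}K(n)\otimes T^{n}f$. Scalar kernels
correspond to a one-point space $Z$.

The window argument of \cite{BD} still works for a contraction if the window is no
longer than the distance from the support of the kernel to the origin. Estimates of
this type go back to Peller; see \cite{Haa}.

\begin{lemma}\label{window}
Let $K$ be supported in $[L,\tau L]$, where $L,\tau\in\mathbb{N}$. Then
$\|K(T)\|\leq(\tau+1)^{1/q}\|K\|_{[q]}$ for every contraction $T$ of $L^{q}(\mu)$.
\end{lemma}

\begin{proof}
Let $a(j)=T^{j}f$ for $0\leq j\leq\tau L$, and $a(j)=0$ otherwise. For $0\leq i<L$
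we have $K(T)f=(I\otimes T^{i})\sum_{n}K(n)\otimes a(n-i)$. By Fubini's theorem,
\[
L\|K(T)f\|_{q}^{q}\leq\sum_{i\in\mathbb{Z}}\Big\|\sum_{n}K(n)\otimes a(n-i)\Big\|_{q}^{q}
\leq\|K\|_{[q]}^{q}(\tau L+1)\|f\|_{q}^{q}.
\]
\end{proof}

Now fix $\delta\in(0,1)$. Throughout this section $R$ is sufficiently large in terms
of $\delta$ and the exponent under consideration. Put
\[
\Gamma=\Gamma_{R},\qquad L_{0}=\lceil\exp(R^{3\delta})\rceil,\qquad Q=L_{0}!,\qquad
Z=\mathbb{Z}/Q\mathbb{Z},
\]
and give $Z$ the uniform probability measure. Note that $\Gamma=-\Gamma$, that
$|\Gamma|\leq\exp(2R^{\delta})$, and that each $\lambda\in\Gamma$ defines a character
$y\mapsto e(\lambda y)$ of $Z$. For a function $F$ on $Z$, possibly vector valued,
let $F_{\lambda}$ be the mean of $e(-\lambda y)F(y)$. For $c:\Gamma\to\mathbb{C}$ put
\[
M_{c}F(y)=\sum_{\lambda\in\Gamma}c(\lambda)e(\lambda y)F_{\lambda},
\]
and let $\|c\|_{(q)}$ be the norm of $M_{c}$ on $L^{q}(Z)$. Thus
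$\max|c|\leq\|c\|_{(q)}$.

If $\varepsilon<1/Q$, the multiplier in Theorem \ref{IWthm} acts on $Q$-periodic
sequences as the projection $M_{\chi_{\Gamma}}$. Its kernel is summable, so we may
apply it to long truncations of a periodic sequence and pass to the limit. The same
reasoning applies to $\Gamma_{R^{\prime}}\subseteq\Gamma$, and therefore
\begin{equation}\label{proj}
\|\chi_{\Gamma_{R^{\prime}}}\|_{(q)}\lesssim R^{\delta}\qquad(R^{\prime}\leq R).
\end{equation}

Let $D(n)=\sum_{\lambda\in\Gamma}e(\lambda n)$. The next lemma is a version of Tao's
adelic form of the Ionescu--Wainger theorem, and the sampling identity in its proof
comes from that work \cite{Tao}.

\begin{lemma}\label{lift}
Let $1<q<\infty$, $L\geq L_{0}$, and $\psi_{L}=L^{-1}\chi_{[L,2L)}$. The kernel
$K(n)(y)=\psi_{L}(n)D(y+n)$ satisfies $\|K\|_{[q]}\lesssim R^{\delta}$.
\end{lemma}

\begin{proof}
For $\psi\in\ell^{1}(\mathbb{Z})$ put
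\[
\mathcal{L}_{\psi}a(y,x)=\sum_{m}\psi(m-x)D(y+m)a(m).
\]
The substitution $y\mapsto y+x$ shows that $\|K\|_{[q]}=\|\mathcal{L}_{\psi_{L}}\|$.
Let $\varepsilon=\exp(-R^{2\delta})$, and let $\theta$ be the real even sequence with
$\widehat{\theta}(\xi)=\zeta(\xi/\varepsilon)$ for $|\xi|\leq\frac12$. Then
$\sum\theta(n)=1$, $\|\theta\|_{1}\lesssim1$, and
$\|\psi_{L}-\psi_{L}\ast\theta\|_{1}\lesssim(\varepsilon L)^{-1}$. We have
$\|\mathcal{L}_{\psi}\|\leq|\Gamma|\|\psi\|_{1}$ for every $\psi$, and
$\|\mathcal{L}_{\psi_{L}\ast\theta}\|\leq\|\mathcal{L}_{\theta}\|$. Since
$|\Gamma|\lesssim\varepsilon L$, it suffices to bound $\mathcal{L}_{\theta}$. By
duality and interpolation, it suffices to bound $\mathcal{L}_{\theta}$ and its
adjoint for one large even integer exponent $q$.

Let $v_{\lambda}\in\ell^{1}(\mathbb{Z})$, $\lambda\in\Gamma$, have Fourier transforms
supported in $[-\varepsilon/2,\varepsilon/2]$. We claim that
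\begin{equation}\label{sample}
\Big\|\sum_{\lambda}e(-\lambda x)v_{\lambda}(x)\Big\|_{\ell^{q}(\mathbb{Z})}
=\Big\|\sum_{\lambda}e(\lambda y)v_{\lambda}(x)\Big\|_{L^{q}(Z\times\mathbb{Z})}.
\end{equation}
Expand the $q$-th powers. The terms with
$\lambda_{1}-\lambda_{2}+\cdots-\lambda_{q}=0$ in $\mathbb{Q}/\mathbb{Z}$ agree on
the two sides. Every other term vanishes on the right, by averaging in $y$. It also
vanishes on the left: the alternating sum is at distance at least
$\exp(-qR^{\delta})>q\varepsilon$ from the integers, while
$v_{\lambda_{1}}\overline{v_{\lambda_{2}}}\cdots\overline{v_{\lambda_{q}}}$ has
spectrum in $[-q\varepsilon/2,q\varepsilon/2]$. This proves (\ref{sample}).

For finitely supported $a$, take
$v_{\lambda}(x)=\sum_{m}\theta(m-x)e(\lambda m)a(m)$. The right side of
(\ref{sample}) is then $\|\mathcal{L}_{\theta}a\|_{q}$. The left side is the norm of
$(D\theta)\ast a$, which is $\lesssim R^{\delta}\|a\|_{q}$ by Theorem \ref{IWthm}.
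For finitely supported $F$ on $Z\times\mathbb{Z}$, take
$v_{\lambda}=\theta\ast F_{\lambda}$. The left side is now
$\|\mathcal{L}_{\theta}^{\ast}F\|_{q}$. The right side is
$\|\theta\ast M_{\chi_{\Gamma}}F\|_{q}$, which is $\lesssim R^{\delta}\|F\|_{q}$ by
(\ref{proj}).
\end{proof}

The following theorem is the heart of the paper. Its bound is a small power of $R$,
although $\Gamma$ has at least a constant times $R^{2}$ elements. The division into
small and large scales follows \cite{MST}.

\begin{theorem}\label{multi}
Let $1<p<\infty$, $p\neq2$, and let $T$ be a contraction of $L^{p}(\mu)$. For
$c:\Gamma\to\mathbb{C}$ put
$\mathcal{W}_{N}=\sum_{\lambda\in\Gamma}c(\lambda)A_{N}(e(\lambda)T)$. Then
\[
\Big\|\sup_{N\geq\exp(R^{4\delta})}|\mathcal{W}_{N}f|\Big\|_{p}
\leq C_{p,\delta}R^{5\delta}\|c\|_{(p)}\|f\|_{p}.
\]
\end{theorem}

\begin{proof}
Normalize $\|c\|_{(p)}=\|f\|_{p}=1$, and write $T_{\lambda}=e(\lambda)T$. For
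$L\geq L_{0}$ put $\Psi_{\lambda,L}=\sum_{n}\psi_{L}(n)T_{\lambda}^{n}$, and define
\[
\mathcal{L}_{L}f(y)=\sum_{\lambda\in\Gamma}e(\lambda y)\Psi_{\lambda,L}f,\qquad
\mathcal{S}_{L}F=\sum_{\lambda\in\Gamma}\Psi_{\lambda,L}F_{\lambda}.
\]
These operators map $L^{p}(\Omega)$ to $L^{p}(Z\times\Omega)$ and back. The first is
$K(T)$ for the kernel $K$ of Lemma \ref{lift}. The adjoint of the second, after the
reflection $y\mapsto-y$, is $K(T^{\ast})$. Lemmas \ref{window} and \ref{lift}, with
the exponents $p$ and $p^{\prime}$, give
\begin{equation}\label{LS}
\|\mathcal{L}_{L}\|+\|\mathcal{S}_{L}\|\lesssim R^{\delta}.
\end{equation}
Let $X=(|\Gamma|Q)^{p^{\prime}}$, so that $\log\log X\lesssim R^{3\delta}$. We shall
use the bound $\|A_{N}(S)(I-S^{n})\|\leq2n/N$, valid for any contraction $S$.

\emph{Small scales.} Define $\widetilde{T}F(y)=TF(y+1)$. This is a contraction of
$L^{p}(Z\times\Omega)$, and $(\widetilde{T}F)_{\lambda}=T_{\lambda}F_{\lambda}$.
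Hence
\[
\mathcal{S}_{L_{0}}A_{N}(\widetilde{T})M_{c}\mathcal{L}_{L_{0}}
=\sum_{\lambda\in\Gamma}c(\lambda)A_{N}(T_{\lambda})\Psi_{\lambda,L_{0}}^{2}.
\]
Apply Theorem \ref{cesaro}(ii) to $\widetilde{T}$, $\mathcal{S}_{L_{0}}$ and the
function $M_{c}\mathcal{L}_{L_{0}}f$. By (\ref{LS}), the maximal function of the left
side over $N\leq X$ has norm $\lesssim R^{5\delta}$. The right side differs from
$\mathcal{W}_{N}$ by an operator of norm at most $8|\Gamma|L_{0}/N$. We bound the
supremum of these errors by their $\ell^{p}$ sum, and use
\[
\sum_{N\geq\exp(R^{4\delta})}(|\Gamma|L_{0}/N)^{p}\lesssim1.
\]

\emph{Large scales.} Let $N>X$ and $m=\lfloor N/Q\rfloor$. Since
$T_{\lambda}^{Q}=T^{Q}$, we have
$A_{m}(T^{Q})\Psi_{\lambda,Q}=A_{mQ}(T_{\lambda})T_{\lambda}^{Q}$. Therefore
\[
A_{m}(T^{Q})\,\mathcal{S}_{Q}M_{c}\mathcal{L}_{Q}
=\sum_{\lambda\in\Gamma}c(\lambda)A_{mQ}(T_{\lambda})T_{\lambda}^{Q}\Psi_{\lambda,Q}.
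\]
By Theorem \ref{cesaro}(i) for the contraction $T^{Q}$, and by (\ref{LS}), the
maximal function of the left side has norm $\lesssim R^{2\delta}$. The right side
differs from $\mathcal{W}_{N}$ by an operator of norm $\lesssim|\Gamma|Q/N$. Finally
$\sum_{N>X}(|\Gamma|Q/N)^{p}\lesssim1$, by the choice of $X$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

We treat the two choices of $\varpi$ together. Most of the proof is devoted to the
following assertion, in which $N$ is a real parameter:
\begin{equation}\label{goal}
\Big\|\sup_{N>0}|K_{N}(T)f|\Big\|_{p}\lesssim\|f\|_{p},\quad\text{and }K_{N}(T)f
\text{ converges a.e.\ as }N\to\infty.
\end{equation}
A bounded range of $N$ involves finitely many powers of $T$, so we may assume that
$N$ is large.

The parameters are chosen in the following order. Take $q\in(1,\infty)$ with $p$
strictly between $2$ and $q$, and write
$1/p=\vartheta/2+(1-\vartheta)/q$. Put $\epsilon=1/(4p^{\prime})$, and choose $A$
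with $\epsilon(\vartheta A-2)\geq1$. Choose $B\geq A+A/\gamma$ as in Proposition
\ref{sums}, and then $0<\delta<\min\{1/(4B),\vartheta\gamma/7\}$. Finally choose
$s_{1}$ so large that \S\ref{s4} applies, for both exponents $p$ and $q$, whenever
$R\geq2^{s_{1}}$.

\medskip\noindent\emph{Part (i). The periodic pieces.}
For $R=2^{s}$ with $s\geq s_{1}$, let $c_{s}(\lambda)=G(-\lambda)$ on
$\Gamma_{R}\setminus\Gamma_{R/2}$, and $c_{s}=0$ elsewhere. When $s=s_{1}$ we read
$\Gamma_{R/2}$ as the empty set. The numbers $G(-\lambda)$ are Fourier coefficients
of a probability measure on $Z$, namely the law of $P(m)$ for $m$ uniform on $Z$ or
on its group of units. Hence (\ref{proj}) gives
$\|c_{s}\|_{(q)}\lesssim R^{\delta}$. Proposition \ref{sums} gives
$\|c_{s}\|_{(2)}\lesssim R^{-\gamma}$, and so
$\|c_{s}\|_{(p)}\lesssim R^{\delta-\vartheta\gamma}$ by interpolation. Put
\[
\mathcal{W}_{X}^{(s)}=\sum_{\lambda}c_{s}(\lambda)A_{X}(e(\lambda)T),\qquad
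\mathcal{M}_{s}f=\sup_{X\geq\exp(R^{4\delta})}|\mathcal{W}_{X}^{(s)}f|.
\]
Theorem \ref{multi} and the choice of $\delta$ give
\begin{equation}\label{Ms}
\|\mathcal{M}_{s}f\|_{p}\lesssim2^{-\delta s}\|f\|_{p}.
\end{equation}
For fixed $s$, $\mathcal{W}_{X}^{(s)}f$ converges a.e.\ as $X\to\infty$, by Theorem
\ref{cesaro}(i).

Let $\phi_{N}(n)$ be $1/N$ times the measure of
$\{t\in(N/2,N]:\lfloor P(t)\rfloor=n\}$. On $(N/2,N]$ the derivative $P^{\prime}$ is
monotone and comparable to $N^{d-1}$. So $\phi_{N}$ has total variation
$O(N^{-d})$, and for $|\beta|\leq\frac12$,
\begin{equation}\label{phi}
|\widehat{\phi_{N}}(\beta)|\lesssim\min\Big\{1,\frac{1}{N^{d}|\beta|}\Big\},\qquad
\widehat{\phi_{N}}(\beta)=\frac1N\int_{N/2}^{N}e(\beta P(t))\,dt+O(|\beta|).
\end{equation}
Let $R(N)=2^{s(N)}$ be the largest power of $2$ with
$\exp(R(N)^{4\delta})\leq N^{1/2}$. Thus $R(N)\approx(\log N)^{1/(4\delta)}$. Define
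\[
\widetilde{K}_{N}(n)=\phi_{N}(n)\sum_{\lambda\in\Gamma_{R(N)}}G(-\lambda)e(\lambda n).
\]
Summation by parts gives
\begin{equation}\label{abel}
\widetilde{K}_{N}(T)=\sum_{s=s_{1}}^{s(N)}\sum_{X}\pi_{N}(X)\mathcal{W}_{X}^{(s)},
\qquad\pi_{N}(X)=X(\phi_{N}(X-1)-\phi_{N}(X)).
\end{equation}
Here $\pi_{N}$ is supported in $X\geq N^{1/2}$, $\sum|\pi_{N}|\lesssim1$, and
$\sum\pi_{N}=\frac12$. Consequently the $s$-th term of $\widetilde{K}_{N}(T)f$ is
dominated by $C\mathcal{M}_{s}f$, and it converges a.e.\ as $N\to\infty$. By
(\ref{Ms}) and dominated convergence in $s$, assertion (\ref{goal}) holds for
$\widetilde{K}_{N}$, with $N$ large.

\medskip\noindent\emph{Part (ii). The error terms.}
We have
\[
\widehat{\widetilde{K}_{N}}(\xi)
=\sum_{\lambda\in\Gamma_{R(N)}}G(\lambda)\widehat{\phi_{N}}(\xi-\lambda).
\]
The set $\Gamma_{R(N)}$ has $N^{o(1)}$ elements, and they are $N^{-o(1)}$ apart. By
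(\ref{phi}), all terms other than that of a nearest point $\lambda=a/b$ to $\xi$
contribute $O(N^{-1/2})$ in total. Suppose that $\xi$ has a representation as in
Proposition \ref{sums}. Since $R(N)\geq(\log N)^{B}$, the fraction in it is this
nearest point, and by (\ref{phi}) the remaining term equals
$\widehat{K_{N}}(\xi)+O((\log N)^{-A})$. If $\xi$ has no such representation, then
$b>(\log N)^{B}$ or $|\xi-a/b|>N^{-d}(\log N)^{B}$. In that case the remaining term
and $\widehat{K_{N}}(\xi)$ are both $O((\log N)^{-A})$. Hence
\[
\|K_{N}-\widetilde{K}_{N}\|_{[2]}\lesssim(\log N)^{-A}.
\]
Next apply (\ref{abel}) and Theorem \ref{multi} to the shift on
$\ell^{q}(\mathbb{Z})$. This gives
$\|\widetilde{K}_{N}\|_{[q]}\lesssim R(N)^{6\delta}\lesssim(\log N)^{2}$, and
trivially $\|K_{N}\|_{[q]}\lesssim\log N$. Interpolating on $\mathbb{Z}$, we obtain
$\|K_{N}-\widetilde{K}_{N}\|_{[p]}\lesssim(\log N)^{2-\vartheta A}$. Both kernels are
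supported in $[L,2^{d+1}L]$ with $L=\lfloor P(N/2)\rfloor$, so Lemma \ref{window}
yields
\begin{equation}\label{err}
\|K_{N}(T)-\widetilde{K}_{N}(T)\|\lesssim(\log N)^{2-\vartheta A}.
\end{equation}

Since $T$ is not positive, we cannot reduce to lacunary $N$. As in \cite{ZK}, we use
$N_{j}=\exp(j^{\epsilon})$ instead. By (\ref{err}) and the choice of $A$,
\[
\|K_{N_{j}}(T)f-\widetilde{K}_{N_{j}}(T)f\|_{p}\lesssim j^{-1}\|f\|_{p}.
\]
We have $N_{j+1}/N_{j}-1\lesssim j^{\epsilon-1}$, and $\varpi(n)\lesssim j^{\epsilon}$
for $n\leq N_{j+1}$. So the kernel
$K_{j}^{\sharp}=\sup_{N_{j}\leq N\leq N_{j+1}}|K_{N}-K_{N_{j}}|$ has total mass
$\lesssim j^{2\epsilon-1}$, and
\[
\Big\|\sup_{N_{j}\leq N\leq N_{j+1}}|K_{N}(T)f-K_{N_{j}}(T)f|\Big\|_{p}
\leq\sum_{n}K_{j}^{\sharp}(n)\|T^{n}f\|_{p}\lesssim j^{2\epsilon-1}\|f\|_{p}.
\]
Since $p(1-2\epsilon)=(p+1)/2>1$, the $p$-th powers of both bounds are summable in
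$j$. Both errors therefore tend to $0$ a.e., and their suprema over $j$ have norm
$\lesssim\|f\|_{p}$. Together with Part (i), this proves (\ref{goal}).

\medskip\noindent\emph{Part (iii). Conclusion.}
For $t\geq1$ put
\[
\mathcal{B}_{t}f=\frac1t\sum_{n\leq t}\varpi(n)T^{P(n)}f
=\sum_{i\geq0}2^{-i}K_{t/2^{i}}(T)f.
\]
By (\ref{goal}) and dominated convergence in $i$, $\mathcal{B}_{t}f$ converges a.e.,
and its maximal function has norm $\lesssim\|f\|_{p}$. For $\varpi=1$ this is the
assertion about $B_{N}(T)$. For the prime weight, summation by parts gives
\[
B_{N}^{\prime}(T)f=\frac{\ell_{N}}{N\log\ell_{N}}\,\mathcal{B}_{\ell_{N}}f
+\frac1N\int_{2}^{\ell_{N}}\frac{\mathcal{B}_{t}f}{(\log t)^{2}}\,dt.
\]
By the prime number theorem the first coefficient tends to $1$, and the second term
is $O(1/\log\ell_{N})\sup_{t}|\mathcal{B}_{t}f|$. This gives the assertion about
$B_{N}^{\prime}(T)$. Convergence in norm follows by dominated convergence.\ \ $\square$

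\section{The Exponent $2$, and an Example}\label{s6}

For $p=1$, Theorem \ref{main} fails along the squares even for measure-preserving
transformations \cite{BM}. The exponent $2$ must be omitted for every $P$, as the
following adaptation of the classical counterexample \cite{Bur} shows.

\begin{proposition}
There are a self-adjoint contraction $T$ of $L^{2}[0,1]$ and $f\in L^{2}[0,1]$ such
that $\{B_{N}(T)f\}$ diverges a.e. The same is true for $B_{N}^{\prime}$.
\end{proposition}

\begin{proof}
By Menshov's theorem there is an orthonormal series $f=\sum c_{j}\varphi_{j}$ in
$L^{2}[0,1]$ which diverges a.e. For scalars $t\in(0,1)$ we have $B_{N}(t)\to0$ as
$N\to\infty$, and $B_{N}(t)\to1$ as $t\to1$. So we can choose
$t_{1},N_{1},t_{2},N_{2},\dots$ in turn, with $N_{k}$ increasing, such that
$B_{N_{k}}(t_{j})\leq2^{-k}$ for $j\leq k$ and $1-B_{N_{k}}(t_{j})\leq2^{-k}$ for
$j>k$. Let $T\varphi_{j}=t_{j}\varphi_{j}$, and let $T=0$ on the orthogonal
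complement. Then
\[
\Big\|B_{N_{k}}(T)f-\sum_{j>k}c_{j}\varphi_{j}\Big\|_{2}\leq2^{-k}\|f\|_{2}.
\]
These differences tend to $0$ a.e., while the tails of the series diverge a.e. The
proof for $B_{N}^{\prime}$ is identical.
\end{proof}

Our final item is a simple operator covered by Theorem \ref{main} to which
domination by a positive operator cannot be applied.

\begin{example}
On the two-point space $\{\pm1\}$, consider the map $a+b\omega\mapsto a+icb\omega$,
where $0<c<1$. By Lemma \ref{elem}(c),
$\frac12(|a+b|^{p}+|a-b|^{p})-|a|^{p}\approx\Phi_{p}(|a|,|b|)$. So by Lemma
\ref{elem}(a) this map is a contraction of $L^{p}$ when $c$ is small in terms of $p$.
On $L^{p}(\{\pm1\}^{\mathbb{Z}})$, let $T$ be this map in the zeroth coordinate,
followed by the Bernoulli shift. Up to a shift, $T^{n}$ applies a matrix with entries
$(1\pm ic)/2$ in $n$ distinct coordinates. Hence any positive operator $T_{+}$ with
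$|Tf|\leq T_{+}|f|$ for all $f$ satisfies $T_{+}^{n}1\geq(1+c^{2})^{n/2}$, and is not
power bounded. Nevertheless, for $p\neq2$, the polynomial and prime averages of $T$
satisfy the maximal inequality and converge a.e.
\end{example}

\end{document}
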